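\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Ergodicity with degenerate Lie transport noise]{Ergodicity of the two-dimensional Navier--Stokes equations with degenerate Lie transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional Navier--Stokes equations with a deterministic force and finitely many modes of stochastic advection by Lie transport have exactly one invariant measure, and that the law of every solution converges to it exponentially fast. There is no additive noise. The viscosity, the smooth force and the nonzero amplitude of the noise are arbitrary. Four Brownian motions suffice on the torus, two on the sphere, and finitely many on any compact surface, with the free boundary condition if there is a boundary. The proof uses the Kunita--It\^o--Wentzell formula to move the roughness of the noise into the metric and the force, from which we deduce that the Malliavin derivative of the solution has dense range.
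\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\paragraph{\bf Purpose of this paper.}
Stochastic advection by Lie transport (SALT) models unresolved fluid motion by a random velocity that carries the vorticity \cite{Holm}. For a viscous two-dimensional fluid driven by a steady force, it leads to the equation
\begin{equation}\label{eq:intro}
\dd\omega+u\cdot\nabla\omega\,\dd t+\sum_{i=1}^N\xi_i\cdot\nabla\omega\circ\dd W^i_t=(\nu\Delta\omega+f)\,\dd t,
\qquad u=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
Here $\xi_i=\nabla^\perp\psi_i$ are given vector fields and $W^i$ are independent Brownian motions. We ask whether the long-time statistics of \eqref{eq:intro} are independent of the initial condition, for a noise that is fixed before $\nu$ and $f$ are chosen. For additive noise on the torus, this is the theorem of Hairer and Mattingly \cite{HM06,HM08}. For transport noise the question has, as far as we know, remained open. We answer it affirmatively.

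Our starting point is the Kunita--It\^o--Wentzell (KIW) formula of Bethencourt de L\'eon, Holm, Luesink and Takao \cite{BHLT}. If $\phi_t$ is the flow of $\sum_i\xi_i\circ\dd W^i_t$ and $K$ is a spatially smooth semimartingale with values in the $k$-forms, then
\begin{equation}\label{eq:KIW}
\dd(\phi_t^*K)=\phi_t^*\Big(\circ\dd K+\sum_i\Lie_{\xi_i}K\circ\dd W^i_t\Big).
\end{equation}
The case of a deterministic tensor field is due to Kunita \cite{Kun81}, and the extension to tensor fields on manifolds is in \cite{BT}. In \cite{BHLT} the formula serves to derive equations of motion and circulation theorems. We use it to prove nondegeneracy. After pull-back, the vorticity is differentiable in time, while the metric $\phi_t^*g$ is as rough as Brownian motion. An identity linking the two can persist only if it survives every variation $\Lie_\xi g$ that the noise generates. This leads to the following result.

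\begin{theorem*}[Exponential ergodicity, simplified version]
On the torus $(\R/2\pi\mathbb Z)^2$, let $\psi_1,\dots,\psi_4$ be any nonzero multiples of $\cos x_1$, $\sin x_1$, $\cos x_2$, $\sin x_2$. For every $\nu>0$ and every smooth $f$ of mean zero, equation \eqref{eq:intro} has a unique invariant probability measure $\sigma$ on the mean-zero functions in $L^2$. There are $C,\gamma>0$ such that
\[
\Big|\E F(\omega_t)-\int F\,\dd\sigma\Big|\le C(1+\|\omega_0\|_{L^2})\,e^{-\gamma t}\Lip(F)
\]
for all initial data and all Lipschitz functions $F$. If $f\ne0$, every finite-dimensional projection of $\sigma$ has a density.
\end{theorem*}

\begin{remark}\rm
The full statement, Theorem \ref{thm:main}, holds on every compact surface and in particular in every smooth bounded planar domain. Its only hypothesis on the noise concerns the Poisson brackets of the $\psi_i$. That hypothesis involves neither $\nu$ nor $f$, and it involves the metric only through its area form.
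\end{remark}

\subsection*{Background.}
Two lines of work meet in this problem.\smallskip

\paragraph{\bf Ergodicity of randomly forced fluids.}
Uniqueness of the invariant measure was first proved for noise acting on all modes \cite{FM}, and then for noise acting on sufficiently many modes; see the monograph \cite{KS}, and \cite{Od} for multiplicative noise of this kind. Hairer and Mattingly \cite{HM06,HM08} treated four additive Fourier modes at every viscosity, after Mattingly and Pardoux \cite{MP} had obtained densities for the projections. Dong and Peng \cite{DP} allowed the amplitudes of the forced modes to depend on the solution. Gerasimovi\v cs and Hairer \cite{GH} proved a H\"ormander theorem for multiplicative noise whose coefficients do not lose derivatives. Bounded random forces are treated in \cite{KNS} and, for the damped Euler equation, in \cite{BFZ}. These results do not cover \eqref{eq:intro}, whose noise is a first-order operator that vanishes at $\omega=0$ and only rearranges the vorticity.\smallskip

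\paragraph{\bf Transport noise.}
Well-posedness for Navier--Stokes equations with transport noise goes back to \cite{BCF,MR}. Exponential mixing of passive scalars is proved in \cite{DKK,GY,LTZ}, and \cite{LTZ} also treats an unforced regularised Euler equation with strong rough noise. For nonlinear equations, many long-time results rest on a scaling limit in which noise at high frequencies acts as an additional viscosity \cite{FGL,FL,Ag,ABL}. The noise is then chosen according to the size of the data. Here it may be arbitrarily weak, so no such reduction to a small effective Reynolds number is available.\smallskip

\paragraph{\bf The main content of this paper.}$\,$
\begin{enumerate}[$\lozenge$]
\item Section \ref{sec:frame} rewrites \eqref{eq:intro} in the frame of the noise, states the bracket condition and gives examples.
\item Section \ref{sec:main} states the ergodic theorem and the nondegeneracy theorem behind it, with a sketch of the latter's proof.
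\item Section \ref{sec:impl} deduces ergodicity from nondegeneracy.
\item Section \ref{sec:proof} proves the nondegeneracy theorem in full.
\item Section \ref{sec:concl} records the limits of the result and some further questions.
\end{enumerate}

\section{Stochastic Navier--Stokes equations in the frame of the noise}\label{sec:frame}

Let $(M,g)$ be a smooth compact connected oriented Riemannian surface with area form $\mu$, interior $M^\circ$ and possibly empty smooth boundary. Define the Poisson bracket by $da\wedge db=\{a,b\}\mu$ and put $X_a=\{a,\cdot\}=\nabla^\perp a$. The field $X_a$ preserves $\mu$, and $[X_a,X_b]=X_{\{a,b\}}$. We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the inner product and norm of $L^2(\mu)$. By Stokes' theorem, $\ip{\{a,b\}}{k}$ is antisymmetric in its three arguments whenever one of them vanishes on $\partial M$.

If $\partial M\neq\emptyset$, let $H=L^2(M)$ and $V=H^1_0(M)$. Otherwise let $H$ and $V$ be the mean-zero subspaces of $L^2(M)$ and $H^1(M)$. Let $G$ be the inverse of $\Delta:H^2\cap V\to H$, and let $\lambda_1>0$ be the first eigenvalue of $-\Delta$ on this domain. Throughout, we fix
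\[
\nu>0,\qquad f\in C^\infty(M)\cap H,\qquad \psi_1,\dots,\psi_N\in C^\infty(M)\cap V,\qquad \xi_i=X_{\psi_i}.
\]
Thus the boundary condition is the free one, $u\cdot n=\omega=0$. As is customary on the torus, the velocity is $u=X_{G\omega}$, with no harmonic part.

We add to \eqref{eq:intro} a deterministic control $c\in L^2_{loc}([0,\infty);\R^N)$ and write $c\cdot\psi=\sum_ic^i\psi_i$. A \emph{solution} is an adapted process with paths in $C([0,\infty);H)\cap L^2_{loc}([0,\infty);V)$ such that, for all $\eta\in C_c^\infty(M^\circ)$,
\begin{equation}\label{eq:weak}
\dd\ip\omega\eta=\Big\langle\omega,\{G\omega+c\cdot\psi,\eta\}+\nu\Delta\eta+\tfrac12\sum_i\xi_i^2\eta\Big\rangle\dd t+\ip f\eta\,\dd t+\sum_i\ip\omega{\xi_i\eta}\,\dd W^i .
\end{equation}
Equation \eqref{eq:intro} is the case $c=0$.

\subsection{Pull-back of the vorticity equation}
Let $\phi_t$ be the flow of $\sum_i\xi_i\circ\dd W^i_t$. The $\xi_i$ are tangent to $\partial M$, so $\phi_t$ is a smooth diffeomorphism of $M$ preserving $\mu$. The spatial derivatives of $\phi_t^{\pm1}$ have moments of all orders, locally uniformly in $t$, and are H\"older continuous in $t$ with every exponent below $1/2$ \cite[Chapter 4]{Kun90}. Let $\Delta_t$, $G_t$ and $\|\nabla\cdot\|_t$ denote the Laplacian, its inverse and the Dirichlet norm for the metric $\phi_t^*g$.

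\begin{lemma}[Pull-back]\label{lem:pull}
An adapted process $\omega$ with the above path regularity solves \eqref{eq:weak} if and only if $\theta_t=\phi_t^*\omega_t$ almost surely solves
\begin{equation}\label{eq:pull}
\partial_t\theta+\{G_t\theta+c\cdot\phi_t^*\psi,\theta\}=\nu\Delta_t\theta+\phi_t^*f\qquad\text{in }V'.
\end{equation}
\end{lemma}

\begin{proof}
This is \eqref{eq:KIW} for the two-form $\omega\mu$. Since $\omega$ need not be smooth, we put the flow on the test function. The pull-back is unitary on $L^2$ and preserves brackets. Moreover,
\[
\dd(\eta\circ\phi_t)=\sum_i(\xi_i\eta)(\phi_t)\circ\dd W^i,\qquad
\dd(\eta\circ\phi_t^{-1})=-\sum_i\xi_i(\eta\circ\phi_t^{-1})\circ\dd W^i .
\]
If $\theta$ solves \eqref{eq:pull}, It\^o's product rule for the pairing of $V'$ with $V$, applied to $\ip{\theta_t}{\eta\circ\phi_t}$, gives \eqref{eq:weak}. Conversely, apply it to $\ip{\omega_t}{\eta\circ\phi_t^{-1}}$. The martingale terms and It\^o corrections cancel because each $\xi_i$ is antisymmetric, and \eqref{eq:pull} remains.
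\end{proof}

\begin{lemma}[Pathwise estimates]\label{lem:est}
Equation \eqref{eq:weak} has a unique solution $\omega_t=S_t(\omega_0,c)$ for every $\omega_0\in H$. Outside one null set, the following hold for all data.
\begin{enumerate}[(i)]
\item We have $\frac{\dd}{\dd t}\|\omega\|^2+2\nu\|\nabla\omega\|^2=2\ip f\omega$. Consequently,
\begin{equation}\label{eq:bound}
\|\omega_{t+s}\|\le e^{-\nu\lambda_1s}\|\omega_t\|+(1-e^{-\nu\lambda_1s})\frac{\|f\|}{\nu\lambda_1}\le\|\omega_t\|+s\|f\|.
\end{equation}
\item The map $(\omega_0,c)\mapsto S_\cdot(\omega_0,c)$ from $H\times L^2(0,T;\R^N)$ to $C([0,T];H)\cap L^2(0,T;V)$ is of class $C^1$. On bounded sets, this map and its derivative are bounded and Lipschitz, with deterministic constants.
\item If $\omega_0^n\rightharpoonup\omega_0$ in $H$, then $S_\cdot(\omega_0^n,0)\to S_\cdot(\omega_0,0)$ in $L^2(0,T;H)$, and weakly in $H$ at each time.
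\end{enumerate}
In addition, for each $\omega_0,c,c'$, almost surely,
\begin{equation}\label{eq:shift}
S_t(\omega_0,c+c')[W]=S_t(\omega_0,c')\Big[W+\int_0^\cdot c\,\dd s\Big].
\end{equation}
\end{lemma}

\begin{proof}
Elliptic regularity and the embedding $H^1\subset L^4$ give, for $a\in H$, $b,\eta\in V$ and $e\in\R^N$,
\begin{equation}\label{eq:bilinear}
|\ip{\{G_ta+e\cdot\phi_t^*\psi,b\}}\eta|\le C\big(\|a\|\,\|\nabla b\|_t+|e|\,\|b\|\big)\|\nabla\eta\|_t .
\end{equation}
The constant is deterministic, since $(M,\phi_t^*g)$ is isometric to $(M,g)$. The left side vanishes when $\eta=b$. For each path, the Galerkin method therefore gives a solution of \eqref{eq:pull}, and every solution satisfies (i).

Put $\|\rho\|_Y^2=\sup_{t\le T}\|\rho_t\|^2+\int_0^T\|\nabla\rho_t\|_t^2\,\dd t$. Suppose that $\theta,\theta',\rho$ have finite $Y$-norm and
\begin{equation}\label{eq:lin}
\partial_t\rho+\{G_t\theta'+c'\cdot\phi_t^*\psi,\rho\}+\{G_t\rho,\theta\}-\nu\Delta_t\rho=r .
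\end{equation}
Test with $\rho$ and use \eqref{eq:bilinear} and Gronwall's lemma. With $\|\cdot\|_{-1,t}$ dual to $\|\nabla\cdot\|_t$, we obtain
\begin{equation}\label{eq:linest}
\|\rho\|_Y^2\le Ce^{C\|\theta\|_Y^2}\Big(\|\rho_0\|^2+\int_0^T\|r\|_{-1,t}^2\,\dd t\Big).
\end{equation}
The difference $\rho=\theta'-\theta$ of two solutions with controls $c'$ and $c$ satisfies \eqref{eq:lin} with $r=-\{(c'-c)\cdot\phi_t^*\psi,\theta\}$. This proves uniqueness and the Lipschitz bound. Uniqueness implies that the Galerkin approximations converge, so the solution is adapted.

The linearisation at $(\theta,c)$ in the direction $(v,e)$ is \eqref{eq:lin} with $\theta'=\theta$, $c'=c$, $\rho_0=v$ and $r=-\{e\cdot\phi_t^*\psi,\theta\}$. The first-order Taylor remainder solves the same equation with zero initial value and
\[
r=-\{G_t(\theta'-\theta)+(c'-c)\cdot\phi_t^*\psi,\theta'-\theta\}.
\]
By \eqref{eq:bilinear} and \eqref{eq:linest}, it is quadratic in the increment of the data. Subtracting the linearised equations at two base points and using the same two estimates completes (ii).

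Part (iii) follows from (i), the Aubin--Lions lemma and uniqueness. Finally, by Girsanov's theorem the right side of \eqref{eq:shift} solves \eqref{eq:weak} with control $c+c'$, so \eqref{eq:shift} follows from uniqueness.
\end{proof}

As usual, uniqueness and continuous dependence make $P_tF(\omega_0)=\E F(S_t(\omega_0,0))$ a Feller Markov semigroup on $H$.

\subsection{The bracket condition}
Let $\g$ be the linear span of the $\psi_i$ and their iterated Poisson brackets. Let $\mathcal G$ be the group generated by the diffeomorphisms $\exp(s\xi_i)$, $s\in\R$.

\begin{definition}\label{def:gen}
The family $\psi_1,\dots,\psi_N$ is \emph{generating} if every continuous linear functional on $C^\infty(M)$ that vanishes on $\g$ agrees on $C_c^\infty(M^\circ)$ with a constant multiple of $\eta\mapsto\int\eta\,\mu$.
\end{definition}

\begin{remark}\rm
On a closed surface this says that $\g+\R$ is dense in $C^\infty(M)$. The property survives multiplying the $\psi_i$ by nonzero constants and adding further stream functions. For a generating family, a functional supported at finitely many interior points that vanishes on $\g$ is zero. In particular, the two-point H\"ormander condition holds:
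\begin{equation}\label{eq:two}
\{(X_\psi(x),X_\psi(y)):\psi\in\g\}=T_xM\oplus T_yM\qquad\text{for distinct }x,y\in M^\circ .
\end{equation}
\end{remark}

\paragraph{\bf Example: Four modes on the torus.}
For $e_k=e^{ik\cdot x}$ we have $\{e_k,e_l\}=-(k_1l_2-k_2l_1)e_{k+l}$. Starting from the wave vectors $\pm(1,0)$ and $\pm(0,1)$, we reach all $(n,1)$, then all $(n,m)$ with $n\neq0$, and then all $(0,m)$ with $m\ne0$. So $\cos x_1,\sin x_1,\cos x_2,\sin x_2$ is a generating family.\smallskip

\paragraph{\bf Example: Two modes on the sphere.}
On the unit sphere in $\R^3$, take $\psi_1=x_3$ and $\psi_2=x_1+x_1x_2$. The field $X_{x_3}$ generates rotations about the third axis, so $X_{x_3}^2\psi_2=-x_1-4x_1x_2$. Hence $\g$ contains $x_1,x_2,x_3$ and $x_1x_2$. By irreducibility under rotations, $\g$ contains all spherical harmonics of a given degree once it contains a nonzero one. For $w=x_1+ix_2$ we have $\{x_3w,w^\ell\}=\pm i\ell w^{\ell+1}$. By induction $\g$ contains all harmonics of positive degree, and the pair is generating.\smallskip

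\paragraph{\bf Example: An arbitrary surface.}
Cover $M$ by finitely many charts $(x,y)$ in which $\mu=dx\wedge dy$, with $y>0$ at interior points and $y=0$ at boundary points. In each chart choose cutoffs $\kappa,\beta$ such that $\kappa=1$ near the support of $\beta$ and $\beta=1$ on a relatively open set $O$, where the sets $O$ cover $M$. Take the stream functions
\[
\kappa y,\qquad \kappa x^3y,\qquad \kappa y^2,\qquad \beta y
\]
from each chart. If $M$ is closed, subtract their means, which changes no bracket. We show that this family is generating.

The identity $\{x^ay^b,x^cy^d\}=(ad-bc)x^{a+c-1}y^{b+d-1}$ shows that $y$ and $x^3y$ generate all $x^ay$. Together with $y^2$ they generate all polynomials divisible by $y$. Thus $\g$ contains $\{h,\beta y\}$ and $\{h',\{h,\beta y\}\}$ for all such polynomials $h,h'$. Let $\Lambda$ vanish on $\g$. By polynomial approximation,
\[
\Lambda(\partial_xh)=\Lambda(\{h',\partial_xh\})=0\qquad\text{for all }h,h'\in C_c^\infty(O\cap M^\circ).
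\]
Take $h'=x^2/2$ near the support of $h$. Then $\{h',\partial_xh\}=\partial_x(x\partial_yh)-\partial_yh$, so $\Lambda(\partial_yh)=0$ as well. Hence $\Lambda$ is locally constant, and therefore constant, in $M^\circ$.\smallskip

For analytic noise on a closed surface, Definition \ref{def:gen} reduces to the condition \eqref{eq:two} that is familiar from passive scalar mixing \cite{DKK}. We will not use this fact later.

\begin{lemma}[Analytic noise]
Suppose that $M$ is closed and that $M$, $\mu$ and the $\psi_i$ are real analytic. If \eqref{eq:two} holds, the family is generating.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the space of distributions vanishing on $\g$. It contains the constants. For $\Lambda\in\mathcal N$ and $\psi\in\g$, the function $s\mapsto\Lambda(\psi\circ\exp(s\xi_i))$ is analytic and has zero Taylor series at $0$. So $\mathcal N$ is invariant under $\mathcal G$.

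The orthogonal projection of $L^2$ onto $\mathcal N\cap H$ therefore commutes with $\mathcal G$. Its Schwartz kernel is annihilated by $X_\psi\oplus X_\psi$ for all $\psi\in\g$, and so is constant off the diagonal. Up to a multiple of the averaging operator, the projection is thus a bounded local operator, that is, multiplication by a function. This function is $\mathcal G$-invariant and hence constant. So $\mathcal N\cap H$ is $\{0\}$ or $H$, and the second case is excluded by $\{0\}\ne\g\subset H$.

Finally, the fields $\chi_*\xi_i$, $\chi\in\mathcal G$, span every tangent space, since differentiating in $\chi$ produces all brackets. Choose finitely many, $Y_1,\dots,Y_n$, that still do so. Their flows lie in $\mathcal G$. Average the pull-backs of $\Lambda\in\mathcal N$ by $\exp(s_1Y_1)\cdots\exp(s_nY_n)$ against a mollifier in $s$ of small support. The result is a smooth element of $\mathcal N$, hence a constant. These constants converge to $\Lambda$ as the support shrinks.
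\end{proof}

\subsection*{Distinctions from other approaches}
Removing transport noise by its flow is classical \cite[Chapter 6]{Kun90}. Testing the Malliavin derivative against a backward equation follows \cite{MP}, and combining a gradient bound with an accessible point follows \cite{HM06,HM08}. The observation that almost sure density of the range can replace quantitative Malliavin bounds appears in \cite{KNS} for bounded forces.

What is new here is the source of nondegeneracy. In \cite{MP,HM06} the nonlinearity spreads randomness through triads of Fourier modes, which ties the computation to the torus. In our argument the nonlinearity drops out, and the decisive term is the variation of the Laplacian with the metric. Accessibility also needs a different argument, because with $f\neq0$ the solutions need not approach a common state when the noise is switched off.

\section{Extension of the Hairer--Mattingly theorem to Lie transport noise}\label{sec:main}

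\begin{theorem}[Exponential ergodicity]\label{thm:main}
In the setting of Section \ref{sec:frame}, suppose that $\psi_1,\dots,\psi_N$ is generating. Then $P_t$ has a unique invariant probability measure $\sigma$ on $H$, and the following hold.
\begin{enumerate}[(i)]
\item There are $C,\gamma>0$ such that, for all $\omega_0\in H$, $t\geq0$ and Lipschitz $F:H\to\R$,
\[
\Big|P_tF(\omega_0)-\int F\,\dd\sigma\Big|\le C(1+\|\omega_0\|)e^{-\gamma t}\Lip(F).
\]
\item For all such $\omega_0$ and $F$, we have $T^{-1}\int_0^TF(\omega_t)\,\dd t\to\int F\,\dd\sigma$ almost surely.
\item If $f\ne0$, the image of $\sigma$ under any continuous linear surjection $\Pi:H\to\R^n$ is absolutely continuous with respect to Lebesgue measure.
\end{enumerate}
\end{theorem}

The main ingredient concerns the derivative of the solution with respect to the noise,
\[
\mathcal A_{\omega_0}:=\partial_cS_1(\omega_0,0):L^2(0,1;\R^N)\to H .
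\]

\begin{theorem}[Nondegeneracy of Lie transport noise]\label{thm:dense}
Suppose that $\psi_1,\dots,\psi_N$ is generating and $f\neq0$. For every $\omega_0\in H$, the operator $\mathcal A_{\omega_0}$ almost surely has dense range.
\end{theorem}

\begin{remark}\rm
Every noise direction $\{\psi,\omega\}$ is tangent to the set of rearrangements of $\omega$, which has infinite codimension. Brackets among the noise fields alone therefore cannot prove Theorem \ref{thm:dense}. The viscosity supplies the missing directions.
\end{remark}

The following outline is only a guide to the complete proof in Section \ref{sec:proof}.

\begin{proof}[Sketch proof of Theorem \ref{thm:dense}]
A vector orthogonal to the range gives a solution $q$ of the backward linearised equation with $\ip{\phi_t^*\psi_i}{\{\theta,q\}}=0$ at all times. Up to sign, $\{\theta,q\}$ represents the momentum map $q\diamond\theta$ of \cite{BHLT}. Only $\phi_t^*\psi_i$ is rough in time, so the KIW formula extends the identity from the $\psi_i$ to all of $\g$. Hence $\{\theta,q\}=0$. The time derivative of this relation is
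\[
\{\nu\Delta_t\theta+\phi_t^*f,q\}-\{\theta,\nu\Delta_tq\}=0 .
\]
Now only the metric and the force are rough, and the KIW formula lets us vary them along any $X_\psi$. The term of highest order in $\psi$ shows that at each point $d\theta=0$ or $dq=0$. Unique continuation then gives $q=0$.
\end{proof}

\section{Implications of nondegeneracy for long-time statistics}\label{sec:impl}

In this section we deduce Theorem \ref{thm:main} from Theorem \ref{thm:dense}. If $f=0$, it follows from \eqref{eq:bound} with $\sigma=\delta_0$. We therefore assume $f\ne0$ and set
\[
R=1+\frac{\|f\|}{\nu\lambda_1},\qquad B=\{\omega\in H:\|\omega\|\le R\}.
\]
By \eqref{eq:bound}, the ball $B$ is invariant for every control. Every solution lies in $B$ from the time $t_0=(\nu\lambda_1)^{-1}\log(1+\|\omega_0\|)$ onwards.\smallskip

\paragraph{\bf A gradient bound.}
Let $\mathcal C$ be the class of bounded $C^1$ functions on $H$ whose derivative is bounded on bounded sets, and put $|F|_1=\sup_B\|DF\|$. By Lemma \ref{lem:est}(ii), $P_t$ preserves $\mathcal C$.

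\begin{lemma}\label{lem:grad}
There is $C_*>0$ such that $|P_2F|_1\le C_*\|F\|_\infty+\frac14|F|_1$ for all $F\in\mathcal C$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We show that for every compact $\mathcal K\subset B\times H$ and every $\varepsilon>0$,
\begin{equation}\label{eq:compact}
|DP_1F(\omega)v|\le C_{\mathcal K,\varepsilon}\|F\|_\infty+\varepsilon|F|_1\qquad\text{for all }(\omega,v)\in\mathcal K .
\end{equation}
Work on the Wiener space $\Omega$ over $[0,1]$. Call $a$ cylindrical if it is a $C_b^\infty$ function of finitely many values of $W$. Fix $(\omega,v)\in\mathcal K$.

The variables $a\,\mathcal A_\omega c$, with $a$ cylindrical and $c$ deterministic, span a dense subspace of $L^2(\Omega;H)$. Indeed, if $Z$ is orthogonal to all of them, then almost surely $\ip Z{\mathcal A_\omega c}=0$ for all $c$ in a countable dense set. Theorem \ref{thm:dense} gives $Z=0$. Hence there are finitely many $a_j,c_j$ such that
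\begin{equation}\label{eq:approx}
\E\Big\|\partial_\omega S_1(\omega,0)v-\sum_ja_j\mathcal A_\omega c_j\Big\|<\varepsilon .
\end{equation}
By Lemma \ref{lem:est}(ii), this inequality persists with the same $a_j,c_j$ in a neighbourhood of $(\omega,v)$.

By \eqref{eq:shift} and the Cameron--Martin theorem,
\[
\E\Big[a\Big(W+s\int_0^\cdot c\Big)F(S_1(\omega,sc))\Big]
=\E\Big[a(W)F(S_1(\omega,0))\,e^{s\int_0^1c\cdot\dd W-s^2\|c\|_{L^2}^2/2}\Big].
\]
The deterministic bounds allow us to differentiate at $s=0$. With $D_ca$ denoting the derivative of $a$ along $\int_0^\cdot c$, this gives
\[
\E\big[a\,DF(S_1)\mathcal A_\omega c\big]=\E\Big[F(S_1)\Big(a\int_0^1c\cdot\dd W-D_ca\Big)\Big].
\]
The right side is bounded by $C_{a,c}\|F\|_\infty$. Since $DP_1F(\omega)v=\E[DF(S_1)\partial_\omega S_1v]$, \eqref{eq:approx} yields the bound in \eqref{eq:compact} on the neighbourhood. A finite cover of $\mathcal K$ proves \eqref{eq:compact}.

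{\bf Step 2.} Let $\omega_0\in B$, $\|v\|\le1$ and $v_s=\partial_\omega S_s(\omega_0,0)v$. Lemma \ref{lem:est} provides a constant $C_0$ such that, for $s\le2$,
\[
\|v_s\|\le C_0,\qquad |P_sF|_1\le C_0|F|_1,\qquad \int_0^1\big(\|\nabla\omega_r\|^2+\|\nabla v_r\|^2\big)\dd r\le C_0 .
\]
Let $\mathcal K$ be the set of $(\omega,v)\in(B\cap V)\times V$ with $\|\nabla\omega\|^2+\|\nabla v\|^2\le L$, which is compact in $H\times H$. The times $s\in(0,1)$ with $(\omega_s,v_s)\notin\mathcal K$ have measure at most $C_0/L$. For each $s\in(0,1)$,
\[
DP_2F(\omega_0)v=\E\big[D(P_1P_{1-s}F)(\omega_s)v_s\big].
\]
Average over $s$, and apply \eqref{eq:compact} to $P_{1-s}F$ whenever $(\omega_s,v_s)\in\mathcal K$. We get
\[
|P_2F|_1\le C_{\mathcal K,\varepsilon}\|F\|_\infty+\big(\varepsilon C_0+C_0^3/L\big)|F|_1 .
\]
It remains to choose $L$ large and $\varepsilon$ small.
\end{proof}

\paragraph{\bf Accessibility of the state of rest.}
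Although the force never stops acting, the noise can bring the fluid close to rest by stirring it rapidly. The mechanism is that of dissipation enhancement by mixing \cite{CKRZ}.

\begin{lemma}\label{lem:mix}
For every $\omega\in L^2(M)$, the weak closure of $\{\chi^*\omega:\chi\in\mathcal G\}$ contains the constant function equal to the mean of $\omega$.
\end{lemma}

\begin{proof}
We may assume that the mean is zero. The closed convex hull of $\{\chi^*\omega\otimes\chi^*\omega:\chi\in\mathcal G\}$ in $L^2(M\times M)$ has a unique element of least norm, which is therefore $\mathcal G$-invariant. As a distribution it is annihilated by $X_\psi\oplus X_\psi$ for all $\psi\in\g$. By \eqref{eq:two} it is constant on the connected set of pairs of distinct interior points. Its integral is zero, so it vanishes. Given $\eta_1,\dots,\eta_n\in L^2$, pairing with $\sum_j\eta_j\otimes\eta_j$ now shows that $\inf_\chi\sum_j\ip{\chi^*\omega}{\eta_j}^2=0$.
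\end{proof}

\begin{lemma}\label{lem:access}
For every $\delta>0$, we have $\inf_{\omega_0\in B}\mathbb P(\|S_2(\omega_0,0)\|<\delta)>0$.
\end{lemma}

\begin{proof}
Give $B$ the weak topology, in which it is compact and metrisable. By Lemma \ref{lem:est}(iii) and Fatou's lemma, $P_t(\cdot,U)$ is lower semicontinuous for each open $U\subset B$. Fix $\omega_0\in B$ and let $\Sigma_t$ be the support of $P_t(\omega_0,\cdot)$ in this topology. Lower semicontinuity and the Markov property give
\begin{equation}\label{eq:supp}
\operatorname{supp}P_s(\omega,\cdot)\subset\Sigma_{t+s}\qquad\text{for all }\omega\in\Sigma_t .
\end{equation}

{\bf Step 1.} We show that $\Sigma_t$ is $\mathcal G$-invariant for $t>0$. Let $\chi=\exp(a\xi_i)$ and $0<\tau<t$. Let $\omega^\tau$ be the solution whose only nonzero control is $c^i=(a/\tau)\mathbf 1_{[t-\tau,t]}$. By \eqref{eq:shift} and the Cameron--Martin theorem, $\omega_t^\tau\in\Sigma_t$ almost surely.

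For $\eta\in C_c^\infty(M^\circ)$, use the test function $\eta_s=\eta\circ\exp((t-s)a\xi_i/\tau)$ in \eqref{eq:weak} on $[t-\tau,t]$. Its time derivative cancels the control term, and all other integrands are bounded uniformly in $\tau$. Thus
\[
\E\big|\ip{\omega_t^\tau}\eta-\ip{\omega_{t-\tau}}{\eta\circ\chi}\big|^2\le C\tau .
\]
Along $\tau=2^{-n}$ we obtain $\omega^\tau_t\rightharpoonup\omega_t\circ\chi^{-1}$ almost surely. So $\omega_t\circ\chi^{-1}\in\Sigma_t$ almost surely, which implies the invariance.

{\bf Step 2.} We show that $0\in\Sigma_t$ for $t>0$. If $M$ is closed, this follows from Step 1 and Lemma \ref{lem:mix}. Otherwise let $r(t)$ be the minimum of the norm on $\Sigma_t$. By \eqref{eq:supp} and \eqref{eq:bound},
\begin{equation}\label{eq:r}
r(t+s)\le r(t)+s\|f\| .
\end{equation}
Suppose that $r(t)>0$. By Step 1 and Lemma \ref{lem:mix}, the minimum is attained at a constant function $k\neq0$. Put $k_s=S_s(k,0)$. We have $k_s\to k$ in $H$ as $s\downarrow0$, and $k\notin H_0^1$. Hence $\|\nabla k_s\|\to\infty$, with the value $\infty$ assigned when $k_s\notin V$. The energy identity then gives $(\|k_s\|-\|k\|)/s\to-\infty$.

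By \eqref{eq:supp}, almost surely $k_s\in\Sigma_{t+s}$ for all rational $s>0$. So $r$ has no finite derivative at $t$. But $r(t)-t\|f\|$ is nonincreasing by \eqref{eq:r}, and so has a finite derivative almost everywhere. Therefore $r=0$ almost everywhere, and \eqref{eq:r} gives $r(t)=0$ for all $t>0$.

{\bf Step 3.} We pass from weak to strong smallness. Choose $s\in(0,1)$ with $s\|f\|<\delta$, and let $\omega_0^n\rightharpoonup0$ in $B$. By \eqref{eq:bound} and Lemma \ref{lem:est}(iii), almost surely
\[
\limsup_n\|S_s(\omega_0^n,0)\|\le\frac1s\int_0^s\big(\|S_t(0,0)\|+(s-t)\|f\|\big)\dd t\le s\|f\|<\delta .
\]
So there is a weakly open neighbourhood $U$ of $0$ in $B$ on which $\mathbb P(\|S_s(\cdot,0)\|<\delta)\ge\frac12$. By Step 2, the lower semicontinuous function $P_{2-s}(\cdot,U)$ is positive on the compact set $B$. It therefore has a positive minimum, and the Markov property completes the proof.
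\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\delta=1/(4C_*)$ and $d(\omega,\omega')=\min(1,\|\omega-\omega'\|/\delta)$ on $B$. Let $F$ be $1$-Lipschitz for $d$. After adding a constant, $0\le F\le1$. Extend $F$ to $H$ by radial projection onto $B$. The extension is a pointwise limit of smooth functions of finitely many coordinates, bounded by $1$ and with gradients bounded by $1/\delta$. Lemma \ref{lem:grad} and the convexity of $B$ therefore give
\[
|P_2F(\omega)-P_2F(\omega')|\le\frac{\|\omega-\omega'\|}{2\delta}\qquad\text{for }\omega,\omega'\in B .
\]
If $\|\omega-\omega'\|\le\delta$, the right side is $\frac12d(\omega,\omega')$. Otherwise $d(\omega,\omega')=1$. In that case let $p_0>0$ be the infimum in Lemma \ref{lem:access} for the radius $\delta/4$. Two independent solutions are within $d$-distance $\frac12$ at time $2$ with probability at least $p_0^2$. So the left side is at most $1-p_0^2/2$.

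By Kantorovich duality, $P_2$ is a strict contraction of the complete space of probability measures on $B$ with the Wasserstein distance of $d$. Let $\sigma$ be its fixed point. Each $\sigma P_t$ is also a fixed point, so $\sigma$ is invariant. Since $d$ is equivalent to the norm distance on $B$, part (i) holds for $\omega_0\in B$ with some $\gamma\in(0,\nu\lambda_1]$.

For general $\omega_0$, apply this from time $t_0$ onwards and use \eqref{eq:bound} before $t_0$. Since $e^{\gamma t_0}\le1+\|\omega_0\|$, we obtain (i). Applying (i) to bounded Lipschitz functions shows that $\sigma$ is the only invariant probability measure on $H$.

For (ii), assume $\int F\,\dd\sigma=0$. The process $F(\omega_t)$ is bounded, and (i) gives $|\E F(\omega_s)F(\omega_t)|\le Ce^{-\gamma|t-s|}$. The time average thus has second moment $O(1/T)$. It tends to zero almost surely along $T=n^2$, and then along all $T$ by boundedness.

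For (iii), let $Z\subset\R^n$ be a Borel null set and fix $\omega_0$ and controls $c_1,\dots,c_n$. For $a\in\R^n$, let $E_a$ be the event that the $C^1$ map $a'\mapsto\Pi S_1(\omega_0,\sum_ja'_jc_j)$ has an invertible derivative at $a$ and sends $a$ into $Z$. By the inverse function theorem, each path belongs to $E_a$ only for a null set of $a$. By Fubini's theorem, $\mathbb P(E_a)=0$ for some $a$. Then $\mathbb P(E_0)=0$, by \eqref{eq:shift} and the Cameron--Martin theorem.

By Theorem \ref{thm:dense}, almost surely the derivative at $0$ is invertible for some $c_1,\dots,c_n$ from a fixed countable dense set. Hence $P_1(\omega_0,\Pi^{-1}Z)=0$. Integrating against $\sigma$ proves (iii).
\end{proof}

\section{Proof of the nondegeneracy theorem}\label{sec:proof}

Two preparatory results are needed. The first combines the KIW formula with the true roughness of Brownian motion, an idea taken from \cite{FS,HP}. It requires no adaptedness, which matters because the solution of the backward equation depends on the future.

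\begin{lemma}[Lie differentiation of pathwise identities]\label{lem:rough}
Let $K$ be a finite tuple of smooth deterministic tensor fields on $M$, and let $r\in\mathbb N$. Almost surely the following holds. Let $(\ell_t)_{0<t<1}$ be any family of bounded linear functionals on the $C^r$ tuples of the same type such that
\begin{equation}\label{eq:ac}
\|\ell_s-\ell_t\|\le\int_t^sa(\tau)\,\dd\tau\quad\text{for }t<s,\qquad\text{with some }a\in L^1_{loc}(0,1).
\end{equation}
If $\ell_t(\phi_t^*K)=0$ for all $t$, then $\ell_t(\phi_t^*\Lie_{\xi_{i_1}}\cdots\Lie_{\xi_{i_n}}K)=0$ for all $t$, $n$ and $i_1,\dots,i_n$.
\end{lemma}

\begin{proof}
There are only countably many iterated Lie derivatives of $K$, so by induction it suffices to treat $n=1$. Fix $t$ and put $\delta_hW=W_{t+h}-W_t$. The It\^o form of \eqref{eq:KIW} gives
\begin{gather*}
\phi_{t+h}^*K-\phi_t^*K=\sum_i\delta_hW^i\,\phi_t^*\Lie_{\xi_i}K+R_h,\\
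R_h=\sum_i\int_t^{t+h}\big(\phi_s^*\Lie_{\xi_i}K-\phi_t^*\Lie_{\xi_i}K\big)\dd W_s^i+\frac12\sum_i\int_t^{t+h}\phi_s^*\Lie_{\xi_i}^2K\,\dd s .
\end{gather*}
Apply the same formula to $\Lie_{\xi_i}K$. The It\^o isometry in $H^{r+2}\subset C^r$ and the moment bounds for the flow then give $\E\|R_h\|_{C^r}^2\le Ch^2$. Thus $\|R_h\|_{C^r}=o(\sqrt h)$ almost surely along $h=2^{-j}$.

Along the same sequence, $h^{-1/2}\delta_hW$ is a stationary Gaussian sequence with correlations $2^{-|j-j'|/2}$. It is ergodic, so almost surely every point of $\R^N$ is a limit point. By Fubini's theorem, almost every path has both of these properties for almost every $t$. This event does not involve $\ell$.

Fix such a path, and such a time $t$ that is also a Lebesgue point of $a$. Then
\[
0=\ell_{t+h}(\phi_{t+h}^*K)-\ell_t(\phi_t^*K)=\sum_i\delta_hW^i\,\ell_t(\phi_t^*\Lie_{\xi_i}K)+o(\sqrt h).
\]
Dividing by $\sqrt h$ and passing to limit points gives $\ell_t(\phi_t^*\Lie_{\xi_i}K)=0$. Continuity extends this to every $t$.
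\end{proof}

The second result is unique continuation for $\partial_t+\nu\Delta_t$, whose coefficients are only H\"older continuous in time. Results at such regularity are known, see \cite{KT}. We derive the one we need from the following classical estimate.

\begin{theorem}[Parabolic Carleman estimate, see {\cite[Theorem 3.1]{Yam}}]\label{thm:carl}
Let $Q$ be the product of a bounded open interval and a planar annulus $\{r_1<|x-x_0|<r_2\}$, $r_1>0$. Let $\zeta=-|x-x_0|^2-A(t-t_*)^2$ with $A>0$. Let $L=\partial_t+a^{jk}(x)\partial_j\partial_k$, where $a$ is symmetric, uniformly elliptic and bounded in $C^2$. There are $\beta,\lambda_0,C$, depending on $a$ only through these bounds, such that with $\Phi=e^{\beta\zeta}$,
\begin{equation}\label{eq:carl}
\int_Q\big(\lambda^3|w|^2+\lambda|\nabla w|^2+\lambda^{-1}|\nabla^2w|^2\big)e^{2\lambda\Phi}\le C\int_Q|Lw|^2e^{2\lambda\Phi}
\end{equation}
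for all $\lambda\ge\lambda_0$ and all $w\in C^{1,2}$ with compact support in $Q$.
\end{theorem}

\begin{lemma}[Unique continuation]\label{lem:uc}
Fix a path of the flow and an open interval $I$. Let $w\in C^{1,2}(I\times M^\circ)$ solve $\partial_tw+\nu\Delta_tw+b\cdot\nabla w=0$, where $b$ is locally bounded. If $w=0$ on $I\times O$ for a nonempty open set $O$, then $w=0$ on $I\times M^\circ$.
\end{lemma}

\begin{proof}
In a chart, the principal coefficients $a^{jk}(t,x)$ of $\nu\Delta_t$ are locally bounded in $C^2_x$ and are $\frac25$-H\"older in $t$. We first show that \eqref{eq:carl} still holds for them.

Choose smooth functions $\kappa_n(t)$, supported in intervals of length $2\tau$, with $\sum_n\kappa_n^2=1$ and $\sum_n|\kappa_n'|^2\le C\tau^{-2}$. Apply Theorem \ref{thm:carl} to $\kappa_nw$, with $a$ frozen at a time in the support of $\kappa_nw$, and sum over $n$. Writing $J$ for the left side of \eqref{eq:carl}, we get
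\[
J\le C\int_Q\big(|Lw|^2+\tau^{-2}|w|^2+\tau^{4/5}|\nabla^2w|^2\big)e^{2\lambda\Phi}.
\]
For $\tau=\lambda^{-4/3}$, the last two terms contribute at most $C(\lambda^{-1/3}+\lambda^{-1/15})J$. They can be absorbed for large $\lambda$, as can bounded first-order terms in $L$.

Now suppose that $w=0$ on $I\times\{|x-x_0|<r\}$, and that the closed disc of radius $3r$ about $x_0$ lies in an interior chart. Fix $t_*\in I$. Choose $A$ so large that $\{\zeta\ge-6r^2\}$ projects into a compact subinterval of $I$. Let $\kappa(\zeta)$ be a cutoff equal to $1$ for $\zeta\ge-5r^2$ and to $0$ for $\zeta\le-6r^2$.

Apply the estimate to $\kappa(\zeta)w$ with $r_1=r/2$ and $r_2=3r$. The integrand on the right is supported in $\{\zeta\le-5r^2\}$. Letting $\lambda\to\infty$ gives $w=0$ on $\{\zeta>-5r^2\}$. Since $t_*$ is arbitrary, $w=0$ on $I\times\{|x-x_0|<2r\}$.

By repeating this doubling, the set of points near which $w$ vanishes for all $t\in I$ is closed in $M^\circ$. It is also open and nonempty, so it is all of $M^\circ$.
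\end{proof}

\subsection{Proof of Theorem \ref{thm:dense}}
Let $g^{-1}$ be the inverse metric. Fix a path for which Lemma \ref{lem:rough} holds with $r=2$ for each $K=\psi_i$ and for $K=(\nu g^{-1},f)$. Let $\theta$ solve \eqref{eq:pull} with $c=0$. Let $p_1\in H$ be orthogonal to the range of $\mathcal A_{\omega_0}$. We show that $p_1=0$ by an argument that is deterministic from here on.\smallskip

{\bf Step 1: Regularity and the backward equation.}
Consider the operators
\[
A_\pm(t)=\nu\Delta_t\pm\{G_t\theta_t,\cdot\}:H^2\cap V\to H .
\]
They depend continuously on $t$ in operator norm. Each generates an analytic semigroup, because
\[
\|\{G_t\theta_t,\rho\}\|\le C\|\theta_t\|\,\|\nabla\rho\|_{L^4}\le\varepsilon\|\rho\|_{H^2}+C_\varepsilon\|\rho\| .
\]
Such a family has maximal $L^2$-regularity \cite{PS}: for a source in $L^2_tH$ and zero initial value, the solution lies in $H^1_tH\cap L^2_t(H^2\cap V)\subset C_tV$. Applying this to $t\theta_t$ shows that $\theta$ has this regularity on $[\varepsilon,1]$ for each $\varepsilon>0$.

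Let $q$ solve the adjoint of the linearisation of \eqref{eq:pull}, backwards from $q_1=\phi_1^*p_1$:
\begin{equation}\label{eq:adj}
\partial_tq+\{G_t\theta,q\}+\nu\Delta_tq=G_tm,\qquad m:=\{\theta,q\}.
\end{equation}
Here $G_tm$ is defined by $\ip{G_tm}\rho=\ip m{G_t\rho}=\ip{\{G_t\rho,\theta\}}q$. By \eqref{eq:bilinear}, the map $q\mapsto G_tm$ is bounded from $V$ to $H$, uniformly on $[\varepsilon,1]$. So \eqref{eq:adj} has a unique variational solution on $(0,1]$, and it is continuous in $H$. Maximal regularity applied to $(1-t)q_t$ gives $q\in H^1_{loc}((0,1);H)\cap C((0,1);V)$. In particular, $m\in C((0,1);L^1(M))$.

Let $c$ be supported in $(0,1)$, and let $\rho$ solve the linearised equation with $\rho_0=0$ and source $-\{c\cdot\phi_t^*\psi,\theta\}$. Then $\rho_1=\phi_1^*\mathcal A_{\omega_0}c$, and duality gives
\[
0=\ip{q_1}{\rho_1}=-\sum_i\int_0^1c^i(t)\ip{\phi_t^*\psi_i}{m_t}\,\dd t .
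\]
Since $c$ is arbitrary,
\begin{equation}\label{eq:orth}
\ip{\phi_t^*\psi_i}{m_t}=0\qquad\text{for all }t\in(0,1)\text{ and all }i .
\end{equation}

{\bf Step 2: The momentum map vanishes.}
For $k\in C^2(M)$, put
\[
\ell_t(k)=\ip k{m_t}=\ip{\{k,\theta_t\}}{q_t}=-\ip{\theta_t}{\{k,q_t\}} .
\]
Mollifying in time shows that $\ell_t(k)$ is locally absolutely continuous, with
\[
\frac{\dd}{\dd t}\ell_t(k)=\ip{\{k,\theta\}}{\partial_tq}-\ip{\partial_t\theta}{\{k,q\}} .
\]
Hence \eqref{eq:ac} holds with $a=C(\|\nabla\theta\|\,\|\partial_tq\|+\|\partial_t\theta\|\,\|\nabla q\|)$. The functions $\psi_j$ and $\Lie_{\xi_{i_1}}\cdots\Lie_{\xi_{i_n}}\psi_j$ span $\g$. By \eqref{eq:orth} and Lemma \ref{lem:rough}, the integrable function $m_t\circ\phi_t^{-1}$ therefore annihilates $\g$. It is constant by Definition \ref{def:gen}, and its integral is zero by Stokes' theorem. Thus
\begin{equation}\label{eq:mzero}
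\{\theta_t,q_t\}=0\qquad\text{for all }t\in(0,1).
\end{equation}
This removes the nonlocal term from \eqref{eq:adj}. With $D_t=\partial_t+\{G_t\theta,\cdot\}$, we now have
\begin{equation}\label{eq:local}
D_t\theta=\nu\Delta_t\theta+\phi_t^*f,\qquad D_tq=-\nu\Delta_tq .
\end{equation}

{\bf Step 3: Variation of the metric.}
We first note that $\theta$ and $q$ are smooth in space on $(0,1)\times M^\circ$. Suppose that locally $\theta\in L^\infty_tH^n\cap L^2_tH^{n+1}$, which holds for $n=1$ by Step 1. Interior elliptic regularity gives $\nabla G_t\theta\in L^\infty_tH^{n+1}$, so $\{G_t\theta,\theta\}\in L^2_tH^n$ locally. The interior parabolic energy estimate, which needs no time regularity of the coefficients, then raises $n$ by one. The same induction applies to $q$. By \eqref{eq:local}, $\theta$, $q$ and all their spatial derivatives are therefore $C^1$ on $(0,1)\times M^\circ$.

By the Jacobi identity, $D_t$ is a derivation of the Poisson bracket. Applying it to \eqref{eq:mzero} gives
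\begin{equation}\label{eq:second}
\{\nu\Delta_t\theta+\phi_t^*f,q\}-\{\theta,\nu\Delta_tq\}=0\qquad\text{on }(0,1)\times M^\circ .
\end{equation}
For a symmetric contravariant two-tensor $\Gamma$, write $\Delta_\Gamma a=\operatorname{div}_\mu(\Gamma\,da)$. Since $\phi_t$ and $X_\psi$ preserve $\mu$,
\[
\Delta_t=\Delta_{\phi_t^*g^{-1}},\qquad \Delta_{\Lie_{X_\psi}g^{-1}}=[X_\psi,\Delta].
\]
Fix $x\in M^\circ$, and now define
\[
\ell_t(\Gamma,k)=\big(\{\Delta_\Gamma\theta_t+k,q_t\}-\{\theta_t,\Delta_\Gamma q_t\}\big)(x).
\]
These functionals are bounded on $C^2$ and locally Lipschitz in $t$. Equation \eqref{eq:second} says that $\ell_t(\phi_t^*K)=0$ for $K=(\nu g^{-1},f)$. Since $\Lie_{[X,Y]}=[\Lie_X,\Lie_Y]$, Lemma \ref{lem:rough} gives $\ell_t(\phi_t^*\Lie_{X_\psi}K)=0$ for all $\psi\in\g$.

Fix $t$, and set $y=\phi_t(x)$, $\omega=\theta_t\circ\phi_t^{-1}$ and $p=q_t\circ\phi_t^{-1}$. In these variables the last identity reads
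\begin{equation}\label{eq:third}
\Big(\big\{\nu[X_\psi,\Delta]\omega+X_\psi f,\,p\big\}-\big\{\omega,\,\nu[X_\psi,\Delta]p\big\}\Big)(y)=0 .
\end{equation}
As a functional of $\psi$, the left side is a distribution supported at the interior point $y$. It vanishes on $\g$, so by Definition \ref{def:gen} it vanishes on all of $C^\infty(M)$.

Take $\psi=b^4$, where $b$ is smooth and $b(y)=0$. Then $X_\psi a=4b^3\{b,a\}$, and
\[
[X_\psi,\Delta]a=-24\,b\,|\nabla b|^2\{b,a\}+b^2\cdot(\text{a smooth function}).
\]
Terms divisible by $b^2$ do not contribute to \eqref{eq:third}, which becomes
\[
-48\,\nu\,|\nabla b|^2\,\{b,\omega\}\,\{b,p\}=0\qquad\text{at }y .
\]
The covector $db(y)$ is arbitrary. A product of two linear forms vanishes identically only if one of them does. Hence
\begin{equation}\label{eq:either}
d\theta_t(x)=0\quad\text{or}\quad dq_t(x)=0\qquad\text{for every }(t,x)\in(0,1)\times M^\circ .
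\end{equation}

{\bf Step 4: Conclusion.}
Let $\varepsilon\in(0,1)$. Since $f\ne0$, equation \eqref{eq:local} shows that $\theta$ does not vanish identically on $(1-\varepsilon,1)$. The only constant function in $V$ is zero. So there are an open interval $I\subset(1-\varepsilon,1)$ and a small disc $O\subset M^\circ$ such that $d\theta\neq0$ on $I\times O$.

By \eqref{eq:either}, $dq=0$ on $I\times O$, and \eqref{eq:local} then gives $\partial_tq=0$ there. Thus $q$ equals a constant $k$ on $I\times O$. Lemma \ref{lem:uc}, applied to $q-k$, gives $q=k$ on $I\times M^\circ$. Since $q_t\in V$, we have $k=0$.

We have shown that $q_t=0$ at times arbitrarily close to $1$. Continuity in $H$ gives $q_1=0$, and so $p_1=0$. \qed

\section{Conclusions and outlook for further research}\label{sec:concl}

The results of this paper are as follows.
\begin{itemize}
\item For a nonzero force, the Malliavin derivative of \eqref{eq:intro} has dense range under a bracket condition on the noise alone.
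\item Under the same condition, \eqref{eq:intro} is exponentially ergodic for every viscosity, smooth force and nonzero noise amplitude.
\item The condition is met by four modes on the torus, two on the sphere and a finite family on any compact surface.
\end{itemize}

The argument leaves the following questions open.
\begin{enumerate}[$\lozenge$]
\item {\bf No-slip walls.} We use the free boundary condition to obtain the deterministic bounds of Lemma \ref{lem:est}. A no-slip wall creates vorticity, and that case is not covered.
\item {\bf Quantitative bounds.} The rate $\gamma$ comes from compactness, so we have no estimate of its dependence on $\nu$ or on the noise amplitude. We also do not prove that the densities in Theorem \ref{thm:main}(iii) are smooth.
\item {\bf Advected quantities.} Lemma \ref{lem:rough} applies to arbitrary tensor fields. It would be natural to test the method on viscous two-dimensional convection and magnetohydrodynamics with SALT, where the momentum map has one further term for each advected form.
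\end{enumerate}

\end{document}
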